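\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsthm, amsmath}

\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Log}{Log}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\theoremstyle{remark}
\newtheorem{example}{Example}

\title[Pointwise asymptotics of orthogonal polynomials]{Pointwise asymptotics\\ of orthogonal polynomials with\\ slowly decaying Verblunsky coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 42C05, 42A20. Secondary: 39A06}
\keywords{Orthogonal polynomials on the unit circle, nonlinear Fourier series, Christ--Kiselev theorem, Luzin's conjecture}

\begin{document}

\begin{abstract}
We determine which conditions on the size of the Verblunsky coefficients force Szeg\H{o}'s asymptotic formula to hold almost everywhere on the unit circle. The condition $\sum |\alpha_n|^2 \log(e+1/|\alpha_n|)<\infty$ is sufficient, and every monotone null sequence violating it is the sequence of moduli of an example in which the formula fails at every point. This locates the endpoint of the theorem of Christ and Kiselev, for both $SU(1,1)$ and $SU(2)$ nonlinear Fourier series. We also find the exact rate of decay under which Carleson's theorem holds for the orthogonal expansions.
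\end{abstract}

\maketitle

\section{Introduction}

To a sequence $\{\alpha_n\}_{n=0}^\infty$ of complex numbers with $|\alpha_n|<1$ one associates the monic polynomials
\[
  \Phi_0=1, \qquad \Phi_{n+1}(z)=z\Phi_n(z)-\overline{\alpha_n}\,\Phi_n^*(z), \qquad \text{where } \Phi_n^*(z)=z^n\overline{\Phi_n(1/\bar z)}.
\]
They are orthogonal with respect to a unique probability measure $d\mu=w\,dm+d\mu_s$ on the unit circle $\T$. Here $m$ is the normalized Lebesgue measure, to which the words ``almost everywhere'' always refer. The numbers $\alpha_n$ are the \emph{Verblunsky coefficients} of $\mu$. We write $\varphi_n=\Phi_n/\|\Phi_n\|$ and $\varphi_n^*=\Phi_n^*/\|\Phi_n\|$, with the norm taken in $L^2(\mu)$.

We call $\mu$ a \emph{Szeg\H{o} measure} if $\sum|\alpha_n|^2<\infty$, or equivalently $\log w\in L^1(m)$. In this case let $D$ be the outer function with $|D|^2=w$ and $D(0)>0$. Szeg\H{o}'s formula
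\begin{equation} \label{eq:szego}
  \lim_{n\to\infty}\varphi_n^*(z)=\frac{1}{D(z)}
\end{equation}
is valid inside the disc and in $L^2(w\,dm)$ (see \cite[Section~2.4]{Si}). Deciding when it is valid at almost every point of $\T$ is an old problem, which goes back to the work of Bernstein, Szeg\H{o} and Steklov (see \cite{BD}). It is the nonlinear counterpart of the convergence problem for Fourier series \cite{TT}, and it arises in scattering theory \cite{DY}.

Several sufficient conditions are known. The method of Christ and Kiselev \cite{CK1,CK2} gives \eqref{eq:szego} almost everywhere when $\{\alpha_n\}\in\ell^p$ for some $p<2$ (see \cite{TT} for the discrete setting). The Menshov--Rademacher theorem gives it when $\sum|\alpha_n|^2\log^2(n+2)<\infty$ (see \cite{DY,BN}). The strong form of the nonlinear Carleson conjecture asserted that $\{\alpha_n\}\in\ell^2$ is enough. Poltoratski \cite{Po} obtained convergence of the moduli in the related setting of Dirac systems. However, Denisov \cite{De1,De2} recently disproved the strong form by constructing a Szeg\H{o} measure for which \eqref{eq:szego} does not hold almost everywhere. This leaves open the question of where between $\ell^p$, $p<2$, and $\ell^2$ convergence breaks down.

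The following theorem answers it. In sums such as \eqref{eq:entropy} the terms with $\alpha_n=0$ are read as zero.

\begin{thmx} \label{thm:A}
\leavevmode
\begin{enumerate}
\item[(a)] Formula \eqref{eq:szego} holds for almost every $z\in\T$ whenever
\begin{equation} \label{eq:entropy}
  \sum_{n=0}^\infty |\alpha_n|^2\log\Big(e+\frac{1}{|\alpha_n|}\Big)<\infty.
\end{equation}
\item[(b)] Let $1>c_0\ge c_1\ge\ldots$ tend to zero and let $\sum c_n^2\log(e+1/c_n)=\infty$. Then there is a measure with $|\alpha_n|=c_n$ for all $n$ such that the sequence $\varphi_n^*(z)/|\varphi_n^*(z)|$ diverges at every $z\in\T$.
\end{enumerate}
\end{thmx}

Thus \eqref{eq:entropy} is the weakest sufficient condition that can be expressed through the decreasing rearrangement of $\{|\alpha_n|\}$. In particular, the Christ--Kiselev theorem does not extend even to the Lorentz space $\ell^{2,1}$. For weighted conditions we obtain the following statement.

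\begin{corx} \label{cor:B}
Let $1\le W_0\le W_1\le\ldots$. Formula \eqref{eq:szego} holds almost everywhere for all measures with $\sum|\alpha_n|^2W_n<\infty$ if and only if
\[
  \liminf_{n\to\infty}\frac{W_n}{\log n}>0.
\]
\end{corx}

The closest earlier positive result is due to Lyons and Yang \cite{LY}. They showed that the partial sums of a Fourier series with $\sum|\alpha_n|^2\log(n+2)<\infty$ form a rough path at almost every point. The ``if'' part of Corollary~\ref{cor:B} can be deduced from this by the theory of \cite{Ly}, and we do not claim it as new. Their hypothesis depends on the positions of the coefficients and does not contain $\ell^p$, whereas \eqref{eq:entropy} contains all the sufficient conditions mentioned so far.

Denisov \cite[Theorem~1.3]{De2} also proved that the analogue of Luzin's conjecture fails in the Szeg\H{o} class: a series $\sum\gamma_n\varphi_n$ with $\{\gamma_n\}\in\ell^2$ need not converge almost everywhere. Here too we find the exact rate of decay. It differs from the previous one by a logarithm.

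\begin{thmx} \label{thm:C}
\leavevmode
\begin{enumerate}
\item[(a)] If $\sum|\alpha_n|^2\log^2(n+2)<\infty$, then $\sum\gamma_n\varphi_n$ converges almost everywhere for every $\{\gamma_n\}\in\ell^2$.
\item[(b)] Let $1>c_0\ge c_1\ge\ldots$ tend to zero and let $\sum c_n^2\log^2(n+2)=\infty$. Then there are a measure satisfying $|\alpha_n|\le c_n$ and \eqref{eq:entropy}, and a sequence $\{\gamma_n\}\in\ell^2$, such that the partial sums of $\sum\gamma_n\varphi_n$ are unbounded almost everywhere.
\end{enumerate}
\end{thmx}

Both halves of Theorem~\ref{thm:A} rest on the quadratic term in the expansion of the transfer matrix. To bound it from above we split the pairs of indices along a binary tree and apply the Carleson--Hunt theorem at each node, in the spirit of \cite{LY}. The tree is adapted to the masses $|\alpha_n|^2$, as in \cite{CK1}. More precisely, it is the alphabetic code of Gilbert and Moore \cite{GM}, whose mean depth is essentially the sum in \eqref{eq:entropy}. The terms of higher order are then removed by an argument of Davie \cite{Da}.

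To make the quadratic term large we use coefficients with a quadratic phase. Such functions were used by Muscalu, Tao and Thiele \cite{MTT} to show that individual multilinear terms are unbounded. Letting the resonant frequency drift towards the point of observation is also the mechanism of \cite{De1}. What we need is an estimate for the whole product which is uniform in all parameters. We get it from a substitution of Harris--Lutz type (see \cite{BL}). As with the quadratic forms used for Jacobi matrices in \cite{Cl,Sw}, the corrected quantity is controlled by summing its relative increments.

Section~\ref{sec:tools} fixes the notation and collects the known facts that we use. Theorem~\ref{thm:A} is proved in Section~\ref{sec:main}, and Section~\ref{sec:special} treats weighted and Orlicz classes. Section~\ref{sec:appl} contains the version for $SU(1,1)$ and $SU(2)$ nonlinear Fourier series, the proof of Theorem~\ref{thm:C}, and the sharp bound $o(\log n)$ for the argument of $\varphi_n^*$ in the Szeg\H{o} class. Examples are given in Section~\ref{sec:examples}.

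\section{Tools} \label{sec:tools}

For integers $0\le s\le t$ the symbol $[s,t)$ denotes an interval of integers. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

Fix $\sigma\in\{1,-1\}$. For $u\in\mathbb{C}$ and $\tau\in\mathbb{R}$ put
\[
  [u]=\begin{pmatrix}0&u\\ \sigma\bar u&0\end{pmatrix}, \qquad R(\tau)=\begin{pmatrix}e^{-i\tau}&0\\0&e^{i\tau}\end{pmatrix}.
\]
Then $\|[u]\|=|u|$ and $[u][v]=\sigma\diag(u\bar v,\bar uv)$. For $z\in\T$ define the transfer matrices
\begin{equation} \label{eq:transfer}
  T_{s,t}(z)=\big(I+[\alpha_sz^s]\big)\big(I+[\alpha_{s+1}z^{s+1}]\big)\cdots\big(I+[\alpha_{t-1}z^{t-1}]\big).
\end{equation}

Orthogonal polynomials correspond to $\sigma=1$. We have (see \cite[Section~1.5]{Si})
\begin{equation} \label{eq:rec}
  \Phi_{n+1}^*=\Phi_n^*-\alpha_nz\Phi_n, \qquad \|\Phi_n\|^2=\prod_{j<n}(1-|\alpha_j|^2).
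\end{equation}
On $\T$ we have $\Phi_n=z^n\overline{\Phi_n^*}$. Hence $\Phi_n^*$ does not vanish there, $|\Phi_{n+1}^*/\Phi_n^*-1|=|\alpha_n|$, and
\begin{equation} \label{eq:row}
  \big(-z\overline{\Phi_t^*},\ \Phi_t^*\big)=\big(-z\overline{\Phi_s^*},\ \Phi_s^*\big)\,T_{s,t}.
\end{equation}
It follows that for every real $\tau$
\begin{equation} \label{eq:ratio}
  \big|\Phi_t^*/\Phi_s^*-e^{i\tau}\big|\le\sqrt2\,\|T_{s,t}-R(\tau)\|.
\end{equation}
With $\Log$ the principal branch, we set
\[
  L_n=\sum_{j<n}\Log\big(\Phi_{j+1}^*/\Phi_j^*\big), \qquad \arg\varphi_n^*=\operatorname{Im}L_n.
\]

The only deep result that we use is the Carleson--Hunt inequality \cite{Ca,Hu}: for every $\{d_n\}\in\ell^2$
\begin{equation} \label{eq:CH}
  \int_\T\sup_{s<t}\Big|\sum_{n=s}^{t-1}d_nz^n\Big|^2dm(z)\le C\sum_{n=0}^\infty|d_n|^2.
\end{equation}
In particular, $\sum d_nz^n$ converges almost everywhere.

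The next two propositions are known. Their proofs are short, so we give them.

\begin{proposition} \label{prop:logs}
Let $q\in\{1,2\}$ and $0\le c_n<1$. If $\sum c_n^2\log^q(n+2)<\infty$, then $\sum c_n^2\log^q(e+1/c_n)<\infty$. For nonincreasing $\{c_n\}$ the converse is also true.
\end{proposition}

\begin{proof}
If $c_n\le1/(n+1)$, then $c_n^2\log^q(e+1/c_n)\le Cc_n^{3/2}\le C(n+1)^{-3/2}$. Otherwise $\log(e+1/c_n)\le C\log(n+2)$. For the converse use $(n+1)c_n^2\le\sum_jc_j^2<\infty$.
\end{proof}

Given square matrices $x_0,x_1,\ldots$ we write
\[
  X_{s,t}=\sum_{s\le n<t}x_n, \quad A_{s,t}=\sum_{s\le j<n<t}x_jx_n, \quad T_{s,t}=(I+x_s)\cdots(I+x_{t-1}).
\]
For $x_n=[\alpha_nz^n]$ this agrees with \eqref{eq:transfer}. A nonnegative sequence $\{\nu_n\}$ will be called a \emph{control} for $\{x_n\}$ if the sums $\nu(s,t)=\sum_{s\le n<t}\nu_n$ satisfy
\[
  \|X_{s,t}\|^2\le\nu(s,t), \qquad \|A_{s,t}\|\le\nu(s,t) \qquad (s\le t).
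\]
The following is a discrete form of the basic estimate of rough path theory \cite{Ly,Da}.

\begin{proposition} \label{prop:davie}
Let $\{\nu_n\}$ be a control for $\{x_n\}$ and let $\delta=10^{-4}$. If $\nu(s,t)\le\delta$, then
\begin{equation} \label{eq:davie}
  \|T_{s,t}-I\|\le2\sqrt{\nu(s,t)}.
\end{equation}
If $\sum\nu_n<\infty$, then $T_{0,t}$ converges as $t\to\infty$.
\end{proposition}

\begin{proof}
Put $Q_{s,t}=I+X_{s,t}+A_{s,t}$ and $v=\nu(s,t)\le\delta$. We show by induction on $t-s$ that
\[
  \|T_{s,t}-Q_{s,t}\|\le40v^{3/2},
\]
which implies \eqref{eq:davie}. For $t-s\le1$ the left-hand side vanishes. Otherwise let $u$ be the largest element of $[s,t)$ with $\nu(s,u)\le v/2$. Then also $\nu(u+1,t)\le v/2$.

Expand the product $Z=Q_{s,u}(I+x_u)Q_{u+1,t}$, giving degree one to $X$ and $x_u$, and degree two to $A$. The terms of degree at most two add up to $Q_{s,t}$. There are nine other terms, each of norm at most $v^{3/2}$. Moreover,
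\begin{multline*}
  T_{s,t}-Z=(T_{s,u}-Q_{s,u})(I+x_u)T_{u+1,t}\\
  +Q_{s,u}(I+x_u)(T_{u+1,t}-Q_{u+1,t}).
\end{multline*}
By the induction hypothesis both differences on the right have norm at most $40(v/2)^{3/2}$, and the remaining factors have norm at most $1+2\sqrt v\le1.02$. Therefore
\[
  \|T_{s,t}-Q_{s,t}\|\le\big(9+40\cdot2^{-1/2}\cdot1.02^2\big)v^{3/2}\le40v^{3/2}.
\]

If $\sum\nu_n<\infty$, then \eqref{eq:davie} gives $\sup_{t\ge s}\|T_{s,t}-I\|\to0$ as $s\to\infty$. Since $T_{0,t}=T_{0,s}T_{s,t}$, the sequence $T_{0,t}$ is bounded, and hence it is a Cauchy sequence.
\end{proof}

\section{Proof of the main theorem} \label{sec:main}

We first construct a control whose integral is bounded by a sum of the form \eqref{eq:entropy}. No group structure is needed for this.

\begin{proposition} \label{prop:control}
Let $x_n(z)=P_nz^n+P_n'z^{-n}$, where $P_n,P_n'$ are square matrices of a fixed size. Put $b_n=\|P_n\|_2+\|P_n'\|_2$ and assume that $B=\sum b_n^2<\infty$. Then there are measurable functions $\nu_n\colon\T\to[0,\infty]$ such that $\{\nu_n(z)\}$ is a control for $\{x_n(z)\}$ at every $z\in\T$, and
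\begin{equation} \label{eq:control}
  \int_\T\sum_{n=0}^\infty\nu_n\,dm\le C\sum_{n=0}^\infty b_n^2\log\frac{eB}{b_n^2}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $B>0$. Set
\[
  p_n=\frac{b_n^2}{2B}+2^{-n-2}, \qquad \xi_n=\sum_{j<n}p_j+\frac{p_n}{2}.
\]
The points $\xi_n$ are strictly increasing, they lie in $(0,1)$, and $|\xi_n-\xi_j|>p_n/2$ for $j\ne n$.

For a half-open dyadic subinterval $J$ of the unit interval let $J^-$ and $J^+$ be its left and right halves, and let $N(J)=\{n\colon\xi_n\in J\}$. The set $N(J)$ is an interval of integers, possibly empty or infinite. Let $\mathcal J$ be the family of those $J$ for which both $N(J^-)$ and $N(J^+)$ are nonempty. For $J\in\mathcal J$ put
\[
  n_J=\min N(J^+), \qquad M_J(z)=\sup\big\{\|X_{s,t}(z)\|_2\colon[s,t)\subset N(J)\big\},
\]
and define
\[
  \nu_n=b_n^2+2\sum_{J\in\mathcal J,\ n_J=n}M_J^2.
\]

For each pair $j<n$ there is exactly one $J\in\mathcal J$ with $j\in N(J^-)$ and $n\in N(J^+)$, and then $j<n_J\le n$. Consequently,
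\[
  A_{s,t}=\sum_{J\in\mathcal J,\ s\le n_J<t}\Big(\sum_{j\in N(J^-)\cap[s,t)}x_j\Big)\Big(\sum_{n\in N(J^+)\cap[s,t)}x_n\Big).
\]
Both inner sums run over subintervals of $N(J)$, so $\|A_{s,t}\|\le\nu(s,t)$. The same decomposition of the double sum in
\[
  \|X_{s,t}\|_2^2=\sum_{s\le n<t}\|x_n\|_2^2+2\operatorname{Re}\sum_{s\le j<n<t}\operatorname{tr}(x_jx_n^*)
\]
gives $\|X_{s,t}\|^2\le\nu(s,t)$. Thus $\{\nu_n\}$ is a control.

Applying \eqref{eq:CH} to each matrix entry we get $\int M_J^2\,dm\le C\sum_{n\in N(J)}b_n^2$. An interval $J\in\mathcal J$ which contains $\xi_n$ contains another point $\xi_j$, so its length exceeds $p_n/2$. The number of such intervals is therefore at most
\[
  2+\log_2(1/p_n)\le3+\log_2(B/b_n^2).
\]
Summation over $J\in\mathcal J$ yields \eqref{eq:control}.
\end{proof}

\begin{corollary} \label{cor:product}
In the notation of Proposition~\ref{prop:control}, if $\sum b_n^2\log(e+1/b_n)<\infty$, then $T_{0,t}(z)$ converges for almost every $z\in\T$.
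\end{corollary}

\begin{proof}
By \eqref{eq:control} we have $\sum\nu_n(z)<\infty$ almost everywhere, and Proposition~\ref{prop:davie} applies.
\end{proof}

We turn to divergence. The next proposition says that, on a suitable arc, an initial part of a block of coefficients with a quadratic phase acts almost as a rotation. The error does not depend on the length of the block.

\begin{proposition} \label{prop:chirp}
There are absolute constants $\varepsilon_0\in(0,1/4]$ and $C_0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, $h>0$, $4\sqrt h\le\lambda\le1$ and $\theta\in\mathbb{R}$. Put $\beta=\varepsilon\sqrt h$ and $S=[s,s+\lfloor\lambda/h\rfloor)$. Assume that
\begin{equation} \label{eq:chirp}
  \alpha_{s+j}=d_j\exp\Big(-ij\theta-ih\frac{j(j+1)}{2}\Big) \qquad (s+j\in S),
\end{equation}
where $\beta\ge d_0\ge d_1\ge\ldots\ge\beta/2$. Then $\sum_{n\in S}|\alpha_n|^2\le\lambda\varepsilon^2$. Moreover, for every $z=e^{i(\theta+\vartheta)}$ with $\lambda/2\le\vartheta\le\lambda$ there are $t>s$ with $[s,t)\subset S$ and a number $\tau$ such that
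\begin{equation} \label{eq:tau}
  \frac{\varepsilon^2}{8}\log\frac{\lambda}{4\sqrt h}\le\tau\le\varepsilon^2\log\frac{e}{\sqrt h}
\end{equation}
and, at the point $z$,
\begin{equation} \label{eq:rotation}
  \max\Big\{\|T_{s,t}-R(\sigma\tau)\|,\ \big|\Phi_t^*/\Phi_s^*-e^{i\tau}\big|,\ |L_t-L_s-i\tau|\Big\}\le C_0\varepsilon.
\end{equation}
\end{proposition}

\begin{proof}
The first assertion holds because $\beta^2\lambda/h=\lambda\varepsilon^2$. Put $\vartheta_j=\vartheta-jh$, let $N\ge1$ be the number of $j\ge0$ with $\vartheta_j\ge\sqrt h$, and let $t=s+N$. Since $(N-1)h\le\lambda-\sqrt h\le\lambda-h$, we have $N\le\lambda/h$, so $[s,t)\subset S$. Also $\sqrt h\le\vartheta_{N-1}\le2\sqrt h$. Comparison with integrals gives
\begin{equation} \label{eq:sums}
  \frac1h\log\frac{\lambda}{4\sqrt h}\le\sum_{j<N}\frac{1}{\vartheta_j}\le\frac1h\log\frac{e}{\sqrt h}, \qquad \sum_{j<N}\frac{1}{\vartheta_j^2}\le\frac{2}{h^{3/2}}.
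\end{equation}
For $0\le j<N$ set
\[
  \kappa_j=\frac{1}{1-e^{-i\vartheta_j}}=\frac12-\frac i2\cot\frac{\vartheta_j}{2}, \qquad \tau_j=\frac{d_j^2}{2}\cot\frac{\vartheta_j}{2},
\]
and let $\tau=\sum_{j<N}\tau_j$. As $0<\vartheta_j\le1$, we have $|\kappa_j|\le2/\vartheta_j$ and $\beta^2/(8\vartheta_j)\le\tau_j\le\beta^2/\vartheta_j$. Hence \eqref{eq:tau} follows from \eqref{eq:sums}.

Let $u_j=\alpha_{s+j}z^{s+j}$. We introduce an approximate primitive $g_j$ of this sequence and its error $r_j$ by
\[
  g_0=0, \qquad g_{j+1}=\kappa_ju_j, \qquad r_j=g_{j+1}-g_j-u_j \qquad (0\le j<N).
\]
Both $|g_j|$ and $|g_{j+1}|$ are at most $2\beta/\vartheta_j\le2\varepsilon\le1/2$. By \eqref{eq:chirp} we have $u_j/d_j=e^{i\vartheta_j}u_{j-1}/d_{j-1}$. Together with $\kappa_j-1=e^{-i\vartheta_j}\kappa_j$ this gives
\[
  |r_0|=d_0|\kappa_0|, \qquad |r_j|=|d_j\kappa_j-d_{j-1}\kappa_{j-1}| \quad (j\ge1).
\]
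The sequences $d_j$ and $\cot(\vartheta_j/2)$ are monotone. So the total variation of $d_j$ is at most $\beta/2$, and that of $\kappa_j$ is at most $1/\sqrt h$. Therefore
\begin{equation} \label{eq:r}
  \sum_{j<N}|r_j|\le4\beta/\sqrt h=4\varepsilon.
\end{equation}

Now consider the corrected matrices $Y_j=T_{s,s+j}(I-[g_j])$. Then $Y_0=I$, and the identity
\[
  (I+[u_j])(I-[g_{j+1}])=I-[g_j]-[r_j]-[u_j][g_{j+1}]
\]
shows that
\[
  Y_{j+1}=Y_j\Big(I-(I-[g_j])^{-1}\big([r_j]+[u_j][g_{j+1}]\big)\Big).
\]
Since $u_j\overline{g_{j+1}}=d_j^2/2+i\tau_j$, we have $I-[u_j][g_{j+1}]=R(\sigma\tau_j)+O(d_j^2+\tau_j^2)$. Also $(I-[g_j])^{-1}=I+O(|g_j|)$. Thus $Y_{j+1}=Y_j(R(\sigma\tau_j)+E_j)$, where
\[
  \|E_j\|\le C\big(|r_j|+|g_ju_jg_{j+1}|+d_j^2+\tau_j^2\big)\le C\Big(|r_j|+\frac{\beta^3}{\vartheta_j^2}+\beta^2\Big).
\]
By \eqref{eq:sums}, \eqref{eq:r} and $N\le1/h$ we obtain $\sum_{j<N}\|E_j\|\le C\varepsilon$.

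Write $\tau(n)=\sum_{j<n}\tau_j$. The matrices $R(\sigma\tau_j)$ are unitary, so for $n\le N$
\[
  \|Y_n-R(\sigma\tau(n))\|\le\prod_{j<n}(1+\|E_j\|)-1\le C\varepsilon.
\]
As $|g_n|\le2\varepsilon$, we also get $\|T_{s,s+n}-R(\sigma\tau(n))\|\le C\varepsilon$. For $n=N$ this and \eqref{eq:ratio} bound the first two quantities in \eqref{eq:rotation}.

Finally, let $\zeta_n=L_{s+n}-L_s-i\tau(n)$. By \eqref{eq:ratio} we have $|e^{\zeta_n}-1|\le C\varepsilon$ for all $n\le N$. If $\varepsilon_0$ is small, then $\zeta_n$ lies within $C\varepsilon$ of a point of $2\pi i\mathbb{Z}$. Since $\zeta_0=0$ and $|\zeta_{n+1}-\zeta_n|\le2\beta+\tau_n\le3\varepsilon$, this point is always zero. Hence $|\zeta_N|\le C\varepsilon$.
\end{proof}

One block serves an arc of length $\lambda/2$. We now cover the circle by such arcs.

\begin{proposition} \label{prop:cover}
Let $q\in\{1,2\}$, let $1>c_0\ge c_1\ge\ldots$ tend to zero, and assume that $\sum c_n^2\log^q(n+2)=\infty$. Put $B_k=\{n\colon2^{-k-1}<c_n\le2^{-k}\}$. Then for all $K\ge1$ and $k_0\ge1$ there are a finite set $\mathcal K$ of integers larger than $k_0$, intervals $S_k\subset B_k$ $(k\in\mathcal K)$, and numbers $\alpha_n$ with $|\alpha_n|=c_n$ $(n\in\bigcup_kS_k)$, which have the following properties, whatever the remaining coefficients are.
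\begin{enumerate}
\item[(a)] $\sum_{k\in\mathcal K}k^q\sum_{n\in S_k}c_n^2\le14K$.
\item[(b)] For every $z\in\T$ there are $k\in\mathcal K$, a nonempty interval $[s,t)\subset S_k$ and a number $\tau$ with $Kk^{1-q}/50\le\tau\le Kk^{1-q}$, such that \eqref{eq:rotation} holds with $\varepsilon=\sqrt{K/k^q}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sets $B_k$ are finite intervals, and $\sum k^q4^{-k}\#B_k=\infty$ by Proposition~\ref{prop:logs}. For $k\ge1$ put
\[
  \varepsilon_k=\sqrt{K/k^q}, \qquad h_k=4^{-k}/\varepsilon_k^2, \qquad \lambda_k=\min\{1,\ h_k\#B_k\}.
\]
Then $\sum\lambda_k=\infty$. This remains true if we keep only those $k>\max\{k_0,4\}$ for which
\[
  \lambda_k\ge2^{-k/2}, \qquad \varepsilon_k\le\varepsilon_0, \qquad 2^{-k}\le\sqrt{h_k}\le\tfrac14\,2^{-3k/4}.
\]
Indeed, the first condition discards a convergent series, and the other two hold for all large $k$. Among these indices choose a finite set $\mathcal K$ with $4\pi\le\sum_{k\in\mathcal K}\lambda_k\le4\pi+1$. Then choose $\theta_k$ so that the arcs $\{e^{i(\theta_k+\vartheta)}\colon\lambda_k/2\le\vartheta\le\lambda_k\}$, $k\in\mathcal K$, cover $\T$.

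Let $S_k$ consist of the first $\lfloor\lambda_k/h_k\rfloor$ elements of $B_k$. Define $\alpha_n$ on $S_k$ by \eqref{eq:chirp}, with $\theta=\theta_k$, $h=h_k$ and the moduli $c_n$. Proposition~\ref{prop:chirp} applies, because $\varepsilon_k\sqrt{h_k}=2^{-k}$. It gives $\sum_{n\in S_k}c_n^2\le\lambda_kK/k^q$, which proves (a). Since $\lambda_k/(4\sqrt{h_k})\ge2^{k/4}$, inequality \eqref{eq:tau} gives
\[
  \frac{\varepsilon_k^2k}{50}\le\frac{\varepsilon_k^2k\log2}{32}\le\tau\le\varepsilon_k^2(1+k\log2)\le\varepsilon_k^2k,
\]
which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(a) Apply Corollary~\ref{cor:product} to $x_n=[\alpha_nz^n]$, for which $b_n=2|\alpha_n|$. By \eqref{eq:row} the sequence $\Phi_n^*$ converges almost everywhere. By \eqref{eq:rec} the norms $\|\Phi_n\|$ have a positive limit, so $\varphi_n^*$ converges almost everywhere too. The limit is $1/D$, because $\varphi_n^*\to1/D$ in $L^2(w\,dm)$ and $w>0$ almost everywhere.

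(b) By Proposition~\ref{prop:logs} we may use Proposition~\ref{prop:cover} with $q=1$ and $K=1$. We do so infinitely many times, each time taking $k_0$ larger than all the indices $k$ used before. For the $n$ which belong to none of the resulting intervals we put $\alpha_n=c_n$.

Fix $z\in\T$. We obtain indices $s_j<t_j$ tending to infinity and numbers $1/50\le\tau^{(j)}\le1$ such that
\begin{equation} \label{eq:notCauchy}
  T_{s_j,t_j}(z)=R(\sigma\tau^{(j)})+o(1), \qquad \frac{\Phi_{t_j}^*(z)}{\Phi_{s_j}^*(z)}=e^{i\tau^{(j)}}+o(1).
\end{equation}
Hence $\varphi_n^*(z)/|\varphi_n^*(z)|$ is not a Cauchy sequence.
\end{proof}

\section{Special cases} \label{sec:special}

We now read off the answer for the two usual scales of sequence spaces, beginning with the weighted one.

\begin{proof}[Proof of Corollary~\ref{cor:B}]
If the lower limit is positive, then \eqref{eq:entropy} holds by Proposition~\ref{prop:logs}. Suppose that it is zero. Let $n_0=0$ and choose integers $n_j\ge\max\{3,2n_{j-1}\}$ with $W_{n_j}\le2^{-j}\log n_j$. Put
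\begin{equation} \label{eq:steps}
  c_n=(n_j\log n_j)^{-1/2} \qquad (n_{j-1}\le n<n_j,\ j\ge1).
\end{equation}
This sequence is nonincreasing and $\sum c_n^2W_n\le\sum2^{-j}$. On the other hand, each interval $[n_{j-1},n_j)$ contributes at least $1/4$ to $\sum c_n^2\log(e+1/c_n)$. Theorem~\ref{thm:A}(b) provides the required measure.
\end{proof}

For Orlicz classes the critical function is $x^2\log(1/x)$.

\begin{theorem} \label{thm:orlicz}
Let $\Theta\colon[0,1)\to[0,\infty)$ satisfy $\Theta(0)=0$. Formula \eqref{eq:szego} holds almost everywhere for all Szeg\H{o} measures with $\sum\Theta(|\alpha_n|)<\infty$ if and only if
\[
  \liminf_{x\to0^+}\frac{\Theta(x)}{x^2\log(1/x)}>0.
\]
\end{theorem}

\begin{proof}
Sufficiency follows from Theorem~\ref{thm:A}(a), since $\alpha_n\to0$. If the lower limit is zero, choose a decreasing sequence $\{y_j\}_{j\ge1}$ with $\log(1/y_j)\ge2^j$ and $\Theta(y_j)\le2^{-j}y_j^2\log(1/y_j)$. Let $\{c_n\}$ be the nonincreasing sequence in which $y_j$ occurs $\lceil1/(y_j^2\log(1/y_j))\rceil$ times. The terms equal to $y_j$ contribute at most $2^{1-j}$ to each of $\sum\Theta(c_n)$ and $\sum c_n^2$, and at least $1$ to $\sum c_n^2\log(e+1/c_n)$. It remains to apply Theorem~\ref{thm:A}(b).
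\end{proof}

\section{Applications} \label{sec:appl}

\subsection{Nonlinear Fourier series}

The partial products of the nonlinear Fourier series with coefficients $\{\alpha_n\}$ are
\[
  G_n(z)=\prod_{j<n}\big(1-\sigma|\alpha_j|^2\big)^{-1/2}\cdot T_{0,n}(z).
\]
For $\sigma=1$ they belong to $SU(1,1)$ (see \cite{TT}). For $\sigma=-1$ the coefficients may be arbitrary complex numbers and $G_n(z)\in SU(2)$. The latter case appears in quantum signal processing \cite{AMT1}, and its pointwise behaviour was studied in \cite{AMT2}. The threshold is the same for both groups.

\begin{theorem} \label{thm:nlft}
Let $\sigma\in\{1,-1\}$. If \eqref{eq:entropy} holds, then $G_n$ converges almost everywhere. If $\{c_n\}$ is as in Theorem~\ref{thm:A}(b), then there are coefficients with $|\alpha_n|=c_n$ such that $G_n(z)$ diverges at every $z\in\T$.
\end{theorem}

\begin{proof}
The first statement follows from Corollary~\ref{cor:product}. For the second take the coefficients from the proof of Theorem~\ref{thm:A}(b). If $G_n(z)$ converged, its limit would have determinant one, so $G_{s_j}(z)^{-1}G_{t_j}(z)$ would tend to $I$. This matrix is a positive multiple of $T_{s_j,t_j}(z)$. By \eqref{eq:notCauchy} the argument of its upper left entry is $-\sigma\tau^{(j)}+o(1)$, a contradiction.
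\end{proof}

\subsection{Luzin's conjecture for orthogonal polynomials}

For a set $S$ of indices we write $\|\alpha\|_S=(\sum_{n\in S}|\alpha_n|^2)^{1/2}$, and similarly for $\gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(a) On $\T$ put $f_j=-\overline{\alpha_jz\Phi_j}$ and $y_n=\gamma_nz^n/\|\Phi_n\|$. The functions $f_j$ are orthogonal in $L^2(\mu)$ and have norms at most $|\alpha_j|$. The norms $\|\Phi_n\|$ are bounded below, so $\sum y_n$ converges almost everywhere. By \eqref{eq:rec} we have $\gamma_n\varphi_n=y_n(1+\sum_{j<n}f_j)$. It is therefore enough to prove the convergence of $\sum_{j<n<t}f_jy_n$ as $t\to\infty$.

Let $\Delta_k=[2^k-1,2^{k+1}-1)$ for $k\ge0$. We partition the set of pairs $j<n$ into rectangles $S'\times S''$ of two kinds. Those of the first kind are $\Delta_k\times[2^{k+1}-1,\infty)$. To get those of the second kind we bisect $\Delta_k$ repeatedly, in $k$ generations, and let $S'$ and $S''$ be the left and right halves of each bisected interval. Then
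\begin{equation} \label{eq:rect}
  \sum_{j<n<t}f_jy_n=\sum_{S'\times S''}\Big(\sum_{j\in S'}f_j\Big)\Big(\sum_{n\in S'',\ n<t}y_n\Big).
\end{equation}
Each term on the right converges almost everywhere as $t\to\infty$. Let $H_{S',S''}$ be the supremum over $t$ of its modulus. By the Cauchy--Schwarz inequality, orthogonality and \eqref{eq:CH},
\[
  \int_\T H_{S',S''}\sqrt w\,dm\le C_\mu\|\alpha\|_{S'}\|\gamma\|_{S''},
\]
where $C_\mu$ depends only on $\mu$. The sum of $\|\alpha\|_{S'}\|\gamma\|_{S''}$ over one generation in $\Delta_k$ is at most $\|\alpha\|_{\Delta_k}\|\gamma\|_{\Delta_k}$. Hence its sum over all rectangles does not exceed
\[
  \sum_{k=0}^\infty\|\alpha\|_{\Delta_k}\big(\|\gamma\|_{\ell^2}+k\|\gamma\|_{\Delta_k}\big)\le C\|\gamma\|_{\ell^2}\Big(\sum_{k=0}^\infty(k+1)^2\|\alpha\|_{\Delta_k}^2\Big)^{1/2}<\infty.
\]
Since $w>0$ almost everywhere, $\sum H_{S',S''}$ is finite almost everywhere. Dominated convergence in \eqref{eq:rect} finishes the proof of (a).

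(b) For $j=1,2,\ldots$ apply Proposition~\ref{prop:cover} with $q=2$, $K=16^j$, and with $k_0\ge32^j$ larger than all the indices used before. Denote the resulting sets by $\mathcal K_j$. Put $\alpha_n=\gamma_n=0$ outside the intervals $S_k$, and
\[
  \gamma_n=8^{-j}k\,\alpha_n\|\Phi_n\| \qquad (n\in S_k,\ k\in\mathcal K_j).
\]
Proposition~\ref{prop:cover}(a) gives $\sum|\gamma_n|^2\le14\sum_j64^{-j}16^j<\infty$. For $n\in S_k$, $k\in\mathcal K_j$, we have $\log(e+1/c_n)\le Ck\le C\,32^{-j}k^2$. So the same inequality shows that the sum in \eqref{eq:entropy} is at most $C\sum_j2^{-j}$. By Theorem~\ref{thm:A}(a), $|\Phi_n^*(z)|$ has a positive limit for almost every $z$.

Fix such a point $z$. For each $j$ take $k\in\mathcal K_j$, $[s,t)$ and $\tau$ from Proposition~\ref{prop:cover}(b). Then $16^j/(50k)\le\tau\le1$ and $\varepsilon=4^j/k$. For large $j$ we get
\[
  \Big|\frac{\Phi_t^*(z)}{\Phi_s^*(z)}-1\Big|\ge\frac\tau2-C_0\frac{4^j}{k}\ge\frac{16^j}{200k}.
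\]
By \eqref{eq:rec},
\[
  \Big|\sum_{n=s}^{t-1}\gamma_n\varphi_n(z)\Big|=8^{-j}k\,|\Phi_t^*(z)-\Phi_s^*(z)|\ge\frac{2^j}{200}|\Phi_s^*(z)|,
\]
and the right-hand side tends to infinity with $j$.
\end{proof}

\subsection{Growth of the argument}

In \cite{De1} it was shown, for Dirac and Krein systems, that square summability does not keep the argument bounded almost everywhere. On the circle we can give the exact rate of growth.

\begin{theorem} \label{thm:growth}
For every Szeg\H{o} measure $\arg\varphi_n^*(z)=o(\log n)$ almost everywhere. For every positive sequence $\eta_n\to0$ there is a Szeg\H{o} measure such that
\[
  \limsup_{n\to\infty}\frac{|\arg\varphi_n^*(z)|}{\eta_n\log n}=\infty \qquad\text{for all } z\in\T.
\]
\end{theorem}

\begin{proof}
Let $U_j=[2^{2^j},2^{2^{j+1}})$, where $j$ is so large that $|\alpha_n|\le1/2$ on $U_j$. Apply Proposition~\ref{prop:control} with $x_n=[\alpha_nz^n]$ on $U_j$ and $x_n=0$ elsewhere, and let $V_j=\sum_n\nu_n$. By \eqref{eq:control} and the concavity of the logarithm,
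\[
  \int_\T V_j\,dm\le C\|\alpha\|_{U_j}^2\log(e\,\#U_j)\le C\,2^j\|\alpha\|_{U_j}^2.
\]
So $\sum_j2^{-j}V_j$ is integrable, and $V_j=o(2^j)$ almost everywhere.

Cutting from the left, we can split any $[s,t)\subset U_j$ into at most $1+V_j/\delta$ pieces, each of which is an interval $[a,b)$ with $\nu(a,b)\le\delta$ followed by at most one more index. By \eqref{eq:ratio} and \eqref{eq:davie} we have $|\Phi_u^*/\Phi_a^*-1|\le0.03$ for $a\le u\le b$. Hence $L_b-L_a=\Log(\Phi_b^*/\Phi_a^*)$, and $|L_b-L_a|\le1$. A single index also changes $L_n$ by at most $1$. Thus $|L_t-L_s|\le2(1+V_j/\delta)$. Adding these bounds we get $\max_{n\in U_j}|L_n|=o(2^j)$ almost everywhere, which proves the first statement.

For the second we may assume that $\eta_n$ is nonincreasing. Let $\varepsilon_j=2^{-j}\varepsilon_0$, and choose integers $N_j\ge16$ with $N_j>14N_{j-1}$ so large that
\[
  \eta_{N_j}\le\frac{\varepsilon_j^2}{j}, \qquad \frac{\varepsilon_j^2}{8}\log\frac{\sqrt{N_j}}{4}-C_0\varepsilon_j\ge\frac{\varepsilon_j^2}{20}\log(14N_j).
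\]
For $l=1,\ldots,13$ define $\alpha_n$ on $[lN_j,(l+1)N_j)$ by \eqref{eq:chirp}, with $\varepsilon=\varepsilon_j$, $h=1/N_j$, $\lambda=1$, $\theta=l/2$ and all moduli equal to $\beta$. Put $\alpha_n=0$ elsewhere. Then $\sum|\alpha_n|^2\le13\sum\varepsilon_j^2<\infty$.

The thirteen arcs have length $1/2$ and cover $\T$. So by Proposition~\ref{prop:chirp}, for all $z$ and $j$ there are $N_j\le s<t\le14N_j$ with $\operatorname{Im}(L_t-L_s)\ge\varepsilon_j^2\log(14N_j)/20$. For $n=s$ or $n=t$ this gives $|\arg\varphi_n^*(z)|\ge j\eta_n(\log n)/40$.
\end{proof}

\section{Examples} \label{sec:examples}

\begin{example} \label{ex:power}
Let $c_n=(n+3)^{-1/2}\log^{-a}(n+3)$ with $a>0$, and consider all measures with $|\alpha_n|\le c_n$. They are all Szeg\H{o} measures if and only if $a>1/2$. By Theorem~\ref{thm:A} they all satisfy \eqref{eq:szego} almost everywhere if and only if $a>1$. By Theorem~\ref{thm:C} the analogue of Carleson's theorem holds for all of them if and only if $a>3/2$.
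\end{example}

\begin{example}
Take the sequence \eqref{eq:steps} with $\log n_j\ge4^j$. Then
\[
  \sum_{n=0}^\infty\frac{c_n}{\sqrt{n+1}}\le\sum_{j=1}^\infty\frac{2}{\sqrt{\log n_j}}<\infty,
\]
so $\{c_n\}$ belongs to the Lorentz space $\ell^{2,1}$. Nevertheless Theorem~\ref{thm:A}(b) applies to it. Hence \eqref{eq:szego} can fail everywhere for coefficients in $\ell^{2,1}$.
\end{example}

\begin{example}
Let $W_n\to\infty$, and let $\{c_k\}$ be the sequence of Example~\ref{ex:power} with $a=5/4$. Split it into finite blocks of arbitrary lengths. Insert between them so many zeros that the resulting sequence $\{\alpha_n\}$ satisfies $\sum|\alpha_n|^2W_n=\infty$. This sequence belongs to no $\ell^p$ with $p<2$. For $W_n=\log(n+2)$ it is therefore covered neither by \cite{CK1,CK2}, nor by \cite{LY}, nor by the Menshov--Rademacher theorem. Condition \eqref{eq:entropy} is not affected by the zeros, so \eqref{eq:szego} holds almost everywhere. The same is true after any change of the arguments of the coefficients.
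\end{example}

\end{document}
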